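\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rmk}{Remark}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Exponential sums of large degree]{Exponential sums of large degree and the dual distance of BCH codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11T23; Secondary 94B15, 11G20.}

\begin{abstract}
Weil's bound for the exponential sum of a polynomial $f$ over $\F_q$ becomes trivial when the degree passes $\sqrt q$. For $q=2^m$, we find the sharp bound for all larger degrees which are $o(q^{2/3})$: unless the trace of $f$ is constant, the sum is at most $(1/2+o(1))q$ in absolute value. Neither the constant nor the range can be improved. It follows that in this range of designed distances, the dual of the binary primitive BCH code has minimum distance asymptotic to $q/4$. We also give an application to class numbers of Artin--Schreier curves over $\F_2$.
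\end{abstract}
\maketitle

\section{Introduction}
\subsection{Historical Background}
Let $q=2^m$ and let $\Tr$ be the trace from $\F_q$ to $\F_2$. For $f\in\F_q[x]$, put
$$\Sigma_q(f)=\sum_{x\in\F_q}(-1)^{\Tr f(x)}.$$
If $f$ has degree at most $N$ and $\Tr f$ is not constant on $\F_q$, then by the work of Weil \cite{We} and of Carlitz and Uchiyama \cite{CU},
\begin{equation}\label{weil}
|\Sigma_q(f)|\leq (N-1)\sqrt q .
\end{equation}
This says nothing once $N\geq\sqrt q+1$, and it is a long standing problem to find what takes its place.

There are strong results for polynomials of special shape. Bourgain and Chang \cite{BC} treated monomials by sum-product methods. Kaufman and Lovett \cite{KL} treated a polynomial of degree below $\sqrt q$ together with a few further monomials whose exponents have small digit sum. Here we assume nothing about $f$ except a bound on its degree.

\subsection{Reformulation}
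The same question is a classical one about codes. For odd $N$, the words $(\Tr f(x))_{x\in\F_q^*}$ with $\deg f\leq N$ and $f(0)=0$ form the dual of the binary primitive narrow-sense BCH code of designed distance $N+2$. Let $d(q,N)$ be the minimum distance of this dual code. The two standard estimates (see Chapter 9 of \cite{MS}) are the Carlitz--Uchiyama bound
$$d(q,N)\geq \frac q2-\frac{N-1}{2}\sqrt q,$$
which comes from (\ref{weil}), and the Sidel'nikov bound
\begin{equation}\label{sidel}
d(q,N)\geq 2^{m-1-\lfloor\log_2N\rfloor}.
\end{equation}
For $N\geq\sqrt q+1$ the first is trivial and the second is below $\sqrt q$. Further bounds were given by Augot and Levy-dit-Vehel \cite{AL}, by Gong, Ding and Li \cite{GDL}, and by Wang, Li, Wu, Zheng and Lu \cite{WLWZL}, where more references may be found. To our knowledge, the asymptotic size of $d(q,N)$ has not been determined for $N$ of size $q^\alpha$ with any $\frac12<\alpha<1$. Theorem \ref{thmcode} determines it for all $\frac12<\alpha<\frac23$.

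\subsection{On class numbers}
Let $f\in\F_2[x]$ have degree $2g+1$, and let $h$ be the class number of the genus $g$ curve $y^2+y=f(x)$. The ratio $h/2^g$ is the analogue of $L(1,\chi)$ for a quadratic character. Littlewood's argument \cite{Lit}, with (\ref{weil}) as the Riemann hypothesis, shows that this ratio and its reciprocal are at most
\begin{equation}\label{littlewood}
(2+o(1))e^\gamma\log_2g,
\end{equation}
where $\gamma$ is Euler's constant. The factor $2$ records the point at which (\ref{weil}) becomes nontrivial. We lower it to $\sqrt3$ in Theorem \ref{thmclass}.

\subsection{Statement of Results}
Our main result is the following.

\begin{thm}\label{main}
For every $\epsilon>0$ there is a $\rho>0$ with the following property. If $q=2^m$ and $f\in\F_q[x]$ has degree at most $\rho q^{2/3}$, then either $\Tr f$ is constant on $\F_q$, or
$$|\Sigma_q(f)|\leq\left(\frac12+\epsilon\right)q.$$
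\end{thm}

Both $\frac12$ and $q^{2/3}$ are best possible. Indeed, by Lemma \ref{lemexample} below, the value $q/2$ occurs in degree at most $\sqrt q+1$, and the value $3q/4$ occurs in degree less than $2q^{2/3}$. For codes, we obtain an asymptotic formula which begins where the Carlitz--Uchiyama bound ends.

\begin{thm}\label{thmcode}
Let $q=2^m\to\infty$, and let $N$ be odd with $N\geq\sqrt q+1$ and $N=o(q^{2/3})$. Then
$$d(q,N)=\left(\frac14+o(1)\right)q.$$
More generally, for fixed $j\geq1$, the smallest support of a $j$-dimensional subcode has size $\left(\frac12-2^{-j-1}+o(1)\right)q$.
\end{thm}

\begin{rmk}
Lemma \ref{lemexample} suggests that $d(q,q^\alpha)\sim2^{-j}q$ for $1-\frac1j<\alpha<1-\frac1{j+1}$. The case $j=1$ follows from (\ref{weil}), and the case $j=2$ is Theorem \ref{thmcode}. We do not prove this for any $j\geq3$.
\end{rmk}

We also have the following improvement of (\ref{littlewood}).

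\begin{thm}\label{thmclass}
Let $f\in\F_2[x]$ have degree $2g+1$, and let $h$ be the class number of $y^2+y=f(x)$. Then as $g\to\infty$, uniformly in $f$,
$$\max\left(\frac{h}{2^g},\frac{2^g}{h}\right)\leq(\sqrt3+o(1))e^\gamma\log_2g.$$
\end{thm}

The proof of Theorem \ref{main} rests on a principle of van Lint and Wilson \cite{vLW}: two spaces of functions which are orthogonal on a set $S$ have dimensions on $S$ adding up to at most $|S|$. We take $S$ to be the support of $\Tr f$. In Stepanov's proof of bounds like (\ref{weil}) (see \cite{Sch}), the trace is cut into two sums. Cutting it into three gives a large family of pairs of almost orthogonal spaces, each of relative dimension $\frac18$.

The difficulty is to show that some such pair is large on $S$, a set about which we know nothing. A min-max theorem for spaces of matrices reduces this, in \S 3, to an inequality for subspaces of polynomials. That inequality is the main new step. We prove it in \S 2 by showing that a certain convex function has almost integral slopes. The theorems are deduced in \S 4.

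\subsection{Notation}
Vector spaces are over an algebraic closure $k$ of $\F_q$. We write $V_w$ for the space of polynomials of degree less than $w$, viewed inside $k[x,x^{-1}]$. Throughout, $S$ is a subset of $\F_q^*$ with
$$s=|S|/q\leq1/4.$$
For a space $U$ of Laurent polynomials, or of vectors of them, $\overline U$ denotes the space of their restrictions to $S$. Implied constants are absolute unless a subscript indicates otherwise.

\section{Working with subspaces of polynomials}

In this section $S$ is arbitrary. Let $D$ and $R$ be powers of $2$ with $D\leq R\leq q/2$. Divide the residues modulo $R$ into the $D$ \emph{blocks} $[iR/D,(i+1)R/D)$, where $0\leq i<D$. Say that a space of polynomials is \emph{$D$-graded} if it is spanned by polynomials each of which has all its exponents in one block modulo $R$. Our aim is the following.

\begin{prop}\label{propgraded}
For $0<\epsilon<1$ there is a $D_0(\epsilon)$ such that if $D\geq D_0(\epsilon)$, then every $D$-graded $U\subset V_{q/2}$ satisfies
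$$\dim U-2\dim\overline U\leq\left(\frac12-2s+\epsilon\right)q.$$
\end{prop}

In other words, $U=V_{q/2}$ is essentially the worst case. We begin with a form of the BCH bound.

\begin{lemma}\label{lembch}
Let $P$ divide $q$, and let $I$ be a set of at most $sP$ consecutive residue classes modulo $P$. On the span of the $x^a$ with $0\leq a<q$ and $a\bmod P\in I$, restriction to $S$ has a kernel of dimension at most $1$.
\end{lemma}
\begin{proof}
Write $a=a'+Pa''$ with $0\leq a'<P$, and put $a^*=a''+a'q/P$. The map $x\mapsto y=x^P$ permutes $\F_q^*$, and $x^a=y^{a^*}$ there. The integers $a^*\in[0,q)$ run through at most $|S|$ consecutive classes modulo $q$. Discard $a^*=q-1$ if it occurs. Since $y^{q-1}=1$, we are left with at most $|S|$ consecutive powers of $y$. These are independent on $S$ by Vandermonde's determinant.
\end{proof}

\subsection{Growth under translation}
For a finite dimensional subspace $X$ of a $k[x,x^{-1}]$-module, let
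$$d_X(t)=\dim(X+x^tX)-\dim X.$$
If $X$ is spanned by monomials whose exponents form $j$ long and well separated intervals, then $d_X(t)=jt$ for small $t$. We will show that any $X$ with $d_X(1)$ bounded behaves in this way at most scales. The next lemma is a special case of Kronecker's classification of pencils.

\begin{lemma}\label{lemstrings}
Let $Y$ be a finite dimensional subspace of a $k[x,x^{-1}]$-module and let $j=d_Y(1)$. Then
$$Y=Y_0\oplus\bigoplus_{i=1}^j\langle y_i,xy_i,\dots,x^{l_i-1}y_i\rangle,$$
where $xY_0=Y_0$, each $l_i\geq1$, and the listed vectors are independent.
\end{lemma}
\begin{proof}
We use induction on $\dim Y$. If $j=0$, take $Y_0=Y$. Otherwise $Y'=Y\cap x^{-1}Y$ has dimension $\dim Y-j$, so it has such a decomposition with $j'=d_{Y'}(1)$ strings. Lengthen each string by one. By counting dimensions, this gives a decomposition of $Y'+xY'$, which has codimension $j-j'$ in $Y$. Complete it with $j-j'$ strings of length one.
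\end{proof}

\begin{lemma}\label{leminteger}
Let $C\geq1$ and $0<\eta<1$, and suppose that $d_X(1)\leq C$. Then $d_X(t)/t$ is within $\eta$ of an integer for all but at most $(C+1)^2\log_2(8C/\eta)$ of the numbers $t=1,2,4,8,\dots$.
\end{lemma}
\begin{proof}
Let $X_\tau=X+xX+\dots+x^\tau X$. Multiplication by $x$ maps $X_{\tau+1}/X_\tau$ onto $X_{\tau+2}/X_{\tau+1}$, so $d_{X_\tau}(1)$ is nonincreasing in $\tau$. The integers $\tau\geq0$ therefore fall into at most $C+1$ maximal intervals on which it is constant. Apply Lemma \ref{lemstrings} to $X_\tau$ at the left endpoint of each interval. Let $\mathcal E$ consist of the nonzero left endpoints and of all the string lengths obtained. Then $|\mathcal E|\leq(C+1)^2$. Apart from the permitted number of exceptions, a power of two $t$ thus satisfies
\begin{equation}\label{avoid}
\mathcal E\cap\left[\frac{\eta t}{2C},2t\right]=\emptyset.
\end{equation}

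Take such a $t$, and let $\tau$ be the left endpoint of the interval containing $t$. By (\ref{avoid}), $\tau<\eta t/2C$ and the interval contains $\tau+t$. Put $Y=X_\tau$ and $j=d_Y(1)$. Since $X\subset Y$,
$$|d_X(t)-d_Y(t)|\leq\dim Y-\dim X\leq C\tau\leq\eta t/2.$$
Also $\dim X_{\tau+t}=\dim Y+jt$. In the notation of Lemma \ref{lemstrings}, this means that the vectors $x^ay_i$ with $0\leq a<l_i+t$ are independent modulo $Y_0$. Hence
$$d_Y(t)=\sum_{i=1}^j\min(l_i,t).$$
By (\ref{avoid}), each of these at most $C$ terms either equals $t$ or is less than $\eta t/2C$. The lemma follows.
\end{proof}

\subsection{A supermodular function}
The class of graded spaces is not preserved by multiplication by $x$. We replace the grading by a penalty which is. Let $\ell=\lfloor sR\rfloor$. For $b$ modulo $R$, let $M_b$ be the span of those $x^a$, $a\in\mathbb Z$, for which $a$ is congruent modulo $R$ to one of $b+1,\dots,b+\ell$. For finite dimensional $U\subset k[x,x^{-1}]$ and $\Lambda\geq0$, define
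\begin{align*}
\delta(U)&=\frac{\ell}{R}\dim U-\frac1R\sum_{b\bmod R}\dim(U\cap M_b),\\
\Gamma_\Lambda(U)&=\dim U-2\dim\overline U-\Lambda\delta(U).
\end{align*}
Both are unchanged when $U$ is replaced by $xU$. For any fixed space $M$, the function $\phi(U)=\dim(U\cap M)$ is supermodular, meaning that
$$\phi(U+U')+\phi(U\cap U')\geq\phi(U)+\phi(U').$$
For $\dim U$ itself there is equality. Taking for $M$ the spaces $M_b$ and the kernel of restriction to $S$, we see that $-\delta$ and $\Gamma_\Lambda$ are supermodular.

\begin{lemma}\label{lemdelta}
We always have $\delta(U)\geq0$, and $\delta(U)\leq\dim U/D$ if $U$ is $D$-graded. If $\Lambda\geq2$ and $U\subset V_q$, then
$$\Gamma_\Lambda(U)\leq(1-2s)q+4q/R.$$
\end{lemma}
\begin{proof}
The leading exponents of the nonzero elements of $U$ form a set of $\dim U$ integers. The dimension of $U\cap M_b$ is at most the number of $a$ in this set with $x^a\in M_b$. Each monomial lies in exactly $\ell$ of the $M_b$, so $\delta(U)\geq0$. A polynomial with exponents in one block lies in at least $\ell-R/D$ of the $M_b$, which gives the second assertion.

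If $U\subset V_q$, then $\dim\overline U\geq\dim(U\cap M_b)-1$ for each $b$, by Lemma \ref{lembch}. Averaging over $b$ gives $\dim\overline U\geq\frac\ell R\dim U-\delta(U)-1$. Thus for $\Lambda\geq2$ we have $\Gamma_\Lambda(U)\leq(1-2\ell/R)q+2$, which suffices.
\end{proof}

For an integer $w\geq0$, let
$$\kappa_\Lambda(w)=\max_{U\subset V_w}\Gamma_\Lambda(U).$$
The maximum is over finitely many values. We have $0\leq\kappa_\Lambda(w)\leq w$, and $\kappa_\Lambda$ is nondecreasing. Let $U_{w,\Lambda}$ be a maximizer of the largest dimension.

\begin{lemma}\label{lemconvex}
The function $\kappa_\Lambda$ is convex, and $U_{w,\Lambda}+xU_{w,\Lambda}\subset U_{w+1,\Lambda}$.
\end{lemma}
\begin{proof}
Drop $\Lambda$ from the notation and let $U=U_w$. For $w\geq1$ we have $U+xU\subset V_{w+1}$ and $U\cap xU\subset xV_{w-1}$. Supermodularity gives $\kappa(w+1)+\kappa(w-1)\geq2\kappa(w)$.

The second claim follows by the usual argument for Harder--Narasimhan filtrations. Let $U'$ be $U$ or $xU$. Then $U'\subset V_{w+1}$, and no subspace of $U'$ has a larger value of $\Gamma$. So
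$$\Gamma(U'+U_{w+1})\geq\Gamma(U_{w+1})+\Gamma(U')-\Gamma(U'\cap U_{w+1})\geq\Gamma(U_{w+1}).$$
By the maximality of $\dim U_{w+1}$, we get $U'\subset U_{w+1}$.
\end{proof}

\subsection{Proof of Proposition \ref{propgraded}}
Let $C=60/\epsilon$ and $\eta=\epsilon/30$, and let $K$ be an integer exceeding $2(C+1)^2\log_2(8C/\eta)$. Put
$$c=2^{-K}\epsilon/32,\qquad A=\lceil 60/(c\epsilon)\rceil,\qquad D_0=2^{A+1}/\epsilon.$$
Since $q>R\geq D\geq D_0$, we have $cq\geq1$, $\epsilon q\geq80$ and $4/R\leq\epsilon/4$. Suppose that some $D$-graded subspace of $V_{q/2}$ violates the Proposition. Then by Lemma \ref{lemdelta}, for each $\Lambda\in\{2,4,\dots,2^A\}$,
$$\kappa_\Lambda(q/2)\geq\left(\frac12-2s+\frac\epsilon2\right)q\geq\frac{\epsilon q}2,\qquad
\kappa_\Lambda(q)\leq\left(1-2s+\frac\epsilon4\right)q.$$
For $q/2\leq w\leq q/2+\epsilon q/8$, convexity now gives
\begin{equation}\label{slope}
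\epsilon\leq\kappa_\Lambda(w+1)-\kappa_\Lambda(w)\leq\frac{\kappa_\Lambda(q)-\kappa_\Lambda(q/2)}{q-w}\leq\frac{1/2-\epsilon/4}{1/2-\epsilon/8}\leq1-\frac\epsilon4.
\end{equation}
So the slope stays away from the integers. We show that this contradicts Lemma \ref{leminteger}.

We first choose $w$ and $\Lambda$. Let $J$ be the set of integers in $[q/2+\epsilon q/32,\,q/2+3\epsilon q/32]$, so that $|J|\geq\epsilon q/20$. For each $\Lambda$, Lemma \ref{lemconvex} gives
$$\sum_{w\in J}d_{U_{w,\Lambda}}(1)\leq\sum_{w\in J}\left(\dim U_{w+1,\Lambda}-\dim U_{w,\Lambda}\right)\leq q.$$
For each $w$ we have $\kappa_{\Lambda/2}(w)\geq\kappa_\Lambda(w)+\frac\Lambda2\delta(U_{w,\Lambda})$, whence
$$\sum_{\Lambda\in\{2,4,\dots,2^A\}}\Lambda\delta(U_{w,\Lambda})\leq2q.$$
By Markov's inequality, there is a pair $(w,\Lambda)$ for which $U=U_{w,\Lambda}$ satisfies both
\begin{equation}\label{goodpair}
d_U(1)\leq C\qquad\text{and}\qquad\Lambda\delta(U)\leq6q/A\leq c\epsilon q/10.
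\end{equation}

The space $\overline U$ lies in the $k[x,x^{-1}]$-module $k^S$, and $d_{\overline U}(1)\leq d_U(1)$. By Lemma \ref{leminteger}, one of the $K$ largest powers of two not exceeding $\epsilon q/32$ is exceptional for neither $U$ nor $\overline U$. Call it $t$. Then $t\geq cq$, and with
$$\Delta=\Gamma_0(U+x^tU)-\Gamma_0(U)=d_U(t)-2d_{\overline U}(t),$$
the ratio $\Delta/t$ is within $3\eta=\epsilon/10$ of an integer.

On the other hand, $U+x^tU\subset V_{w+t}$ and $U\cap x^tU\subset x^tV_{w-t}$. Since $-\delta$ is supermodular and $\delta\geq0$, the value of $\delta$ on each of these two spaces is at most $2\delta(U)$. Also $\Gamma_0(U\cap x^tU)\geq\Gamma_0(U)-\Delta$. Therefore
\begin{align*}
\kappa_\Lambda(w+t)&\geq\kappa_\Lambda(w)+\Delta-\Lambda\delta(U),\\
\kappa_\Lambda(w-t)&\geq\kappa_\Lambda(w)-\Delta-\Lambda\delta(U).
\end{align*}
The bounds (\ref{slope}) hold throughout $[w-t,w+t]$, and $\Lambda\delta(U)\leq\epsilon t/10$ by (\ref{goodpair}). We conclude that
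$$\frac{9\epsilon}{10}\leq\frac\Delta t\leq1-\frac{3\epsilon}{20},$$
which is a contradiction. \qed

\section{On generic subspaces}
\subsection{Preliminaries}
We use the min-max theorem for the noncommutative rank of a space of matrices. It goes back to Fortin and Reutenauer \cite{FR}. For a proof of the following form in every characteristic, see Ivanyos, Qiao and Subrahmanyam \cite{IQS}. It is stated there for square matrices, and the general case follows by padding with zeros.

\begin{lemma}\label{lemnc}
Let $\mathcal B$ be a linear space of linear maps $Z\to Z'$ between finite dimensional spaces over $k$. For $X\subset Z$, let $\mathcal BX$ be the span of all images of $X$ under $\mathcal B$. Then for some $n\geq1$, the space $\mathcal B\otimes \mathrm{Mat}_n(k)$ contains a map of rank
$$n\min_{X\subset Z}\left(\codim X+\dim\mathcal BX\right),$$
where the minimum is over subspaces of $Z$.
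\end{lemma}

Write $m=m_1+m_2+m_3$ with $|m_j-m/3|<1$, and let $R_j=2^{m_j}$. Each integer $0\leq a<q$ has three \emph{digits}, defined by
$$a=a_1+R_1a_2+R_1R_2a_3,\qquad0\leq a_j<R_j.$$
Fix $0<\epsilon<1$ and a power of two $D\geq D_0(\epsilon)$, and suppose that $R_1\geq D$. We will apply \S 2 with $R=R_1$. Let $T=R_1/D$ be the length of a block.

For $0\leq\theta\leq1$ with $\theta R_2$ an integer, let $E_\theta$ be the span of the $x^a$ with
$$a_1<T,\qquad a_2<\theta R_2,\qquad a_3<R_3/2.$$
For $v=(v_0,\dots,v_{D-1})\in(k^n)^D$ and $u\in E_1$, we identify $v\otimes u$ with $\sum_iv_ix^{iT}u\in k[x]^n$. In particular, $k^D\otimes E_1=V_{q/2}$. For a subspace $W\subset(k^n)^D$, let $W^\perp$ be its orthogonal space under the nondegenerate pairing $\sum_iv_i\cdot v'_{D-1-i}$. Finally, put
$$\varphi_W(\theta)=\frac1{nq}\dim\overline{W\otimes E_\theta}.$$

\subsection{Choice of the subspace}
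If $\dim W=nD/2$, then $W\otimes E_1$ has dimension $nq/4$, and plainly $\varphi_W(1)\leq s$. Proposition \ref{propgraded} shows that a generic $W$ nearly attains this bound.

\begin{lemma}\label{lemW}
For some $n\geq1$, there is a $W\subset(k^n)^D$ of dimension $nD/2$ such that $\varphi_W(1)$ and $\varphi_{W^\perp}(1)$ are both at least $s-\epsilon/2$.
\end{lemma}
\begin{proof}
Let $Z=k^{D/2}\otimes E_1$, which has dimension $q/4$. Each linear map $k^{D/2}\to k^D$ induces a map $Z\to V_{q/2}$, which we follow by restriction to $S$. Let $\mathcal B$ be the resulting space of maps $Z\to k^S$.

Given $X\subset Z$, let $Y\subset E_1$ be the span of the coordinates of its elements, and let $U=k^D\otimes Y$. Then $U$ is $D$-graded, $\mathcal BX=\overline U$, and $\dim X\leq\frac12\dim U$. By Proposition \ref{propgraded},
$$\codim X+\dim\mathcal BX\geq\frac q4-\frac12\left(\dim U-2\dim\overline U\right)\geq\left(s-\frac\epsilon2\right)q.$$
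Lemma \ref{lemnc} now provides $n$ and a map $(k^n)^{D/2}\to(k^n)^D$ such that any $W$ containing its image has $\varphi_W(1)\geq s-\epsilon/2$.

This inequality therefore defines a nonempty Zariski open subset of the Grassmannian of subspaces of dimension $nD/2$. The Grassmannian is irreducible and $W\mapsto W^\perp$ is an automorphism of it. So we may choose $W$ with both $W$ and $W^\perp$ in this open set.
\end{proof}

We next halve the range of the second digit. When $0<s<\frac14$, this loses less than half of the dimension.

\begin{lemma}\label{lemhalf}
With $W$ as in Lemma \ref{lemW},
$$\varphi_W(1/2)+\varphi_{W^\perp}(1/2)\geq s+\frac{s(1/4-s)}{1-s}-\frac\epsilon2+O(q^{-1/3}).$$
\end{lemma}
\begin{proof}
Let $\varphi$ be $\varphi_W$ or $\varphi_{W^\perp}$. We have $E_\theta=\sum_{0\leq i<\theta R_2}x^{iR_1}E_{1/R_2}$. So $\varphi$ is concave, by the argument at the start of the proof of Lemma \ref{leminteger} with $x^{R_1}$ in place of $x$.

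Let $\theta_0=\lfloor sR_2\rfloor/R_2=s+O(q^{-1/3})$. Apply Lemma \ref{lembch} with $P=R_1R_2$ in each of the $n$ coordinates. This shows that $\varphi(\theta_0)\geq\theta_0/4-1/q$. By concavity,
$$\varphi(1/2)\geq\frac{\frac12\varphi(\theta_0)+(\frac12-\theta_0)\varphi(1)}{1-\theta_0}\geq\frac{s(5/8-s)}{1-s}-\frac\epsilon4+O(q^{-1/3}).$$
Adding the two bounds gives the lemma.
\end{proof}

\begin{rmk}
The obvious choice of $W$, which gives the monomials with every $a_j<R_j/2$, would not do. Let $12\mid m$ and let $S$ be the group of fifth powers. These monomials then span a space of dimension $(\frac18-(\frac3{10})^3+o(1))q=(0.098+o(1))q$ on $S$, which is less than $|S|/2$.
\end{rmk}

\section{Exponential Sums, Codes and Class Numbers}
\subsection{A gap in the weights}
We now specialize $S$ to the support of a trace.

\begin{prop}\label{propgap}
For $0<\epsilon<1$ there is a $\rho>0$ with the following property. Let $1\leq\deg f\leq\rho q^{2/3}$ and $S=\{x\in\F_q^*:\Tr f(x)=1\}$. If $s\leq1/4$, then $s(1/4-s)\leq\epsilon$.
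\end{prop}
\begin{proof}
Choose $D$ as in \S 3. The hypothesis gives $q^{-1/3}\leq\rho^{1/2}$, so $R_1\geq D$ if $\rho$ is small. Write $\Tr f=G_1+G_2+G_3$, where
$$G_3=\sum_{0\leq i<m_1}f^{2^i},\qquad G_1=\sum_{m_1\leq i<m_1+m_2}f^{2^i},\qquad G_2=\sum_{m_1+m_2\leq i<m}f^{2^i}.$$
These are polynomials of degree at most $\rho q$ in $x$, $x^{R_1}$ and $x^{R_1R_2}$ respectively. Put $e_1=R_2R_3$, $e_2=R_3$ and $e_3=1$. Modulo $q-1$, multiplication by $e_j$ takes every exponent of $G_j$ into $[0,\rho q]$. It also rotates the digits of an integer $0\leq a<q$, taking $a$ into $[a_jq/R_j,(a_j+1)q/R_j)$.

Consider the bilinear form
$$B(u,u')=\sum_{x\in S}u(x)u'(x)=\sum_{j=1}^3B_j(u,u'),\qquad B_j(u,u')=\sum_{x\in\F_q^*}G_j(x)u(x)u'(x).$$
Let $0\leq a,b<q$. If $B_j(x^a,x^b)\neq0$, then $G_j$ has an exponent congruent to $-a-b$ modulo $q-1$. Multiplying by $e_j$, we find that
$$(a_j+b_j)q/R_j+r=\nu(q-1)$$
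for some $0\leq r\leq\rho q+2q/R_j-2$ and $\nu\in\{0,1,2\}$. With $H_j=\rho R_j+2$, this gives
\begin{equation}\label{band}
\nu R_j-H_j\leq a_j+b_j\leq\nu R_j.
\end{equation}

Restrict $B$ to $k^D\otimes E_{1/2}$, so that the second and third digits lie in the lower halves of their ranges. Call $a$ \emph{interior} if $a_1$ is at distance more than $H_1$ from every multiple of $T$, and for $j=2,3$ the digit $a_j$ is at distance more than $H_j$ from every multiple of $R_j/2$. All but $O(D\rho^{1/2}q)$ exponents are interior.

Let $a$ be interior. Then (\ref{band}) is impossible for $j=2,3$. For $j=1$ it forces $\nu=1$, and if $a_1$ lies in block $i$, then $b_1$ must lie in block $D-1-i$. Let $B'$ be the form which agrees with $B$ on pairs $(x^a,x^b)$ whose block indices add up to $D-1$, and which vanishes on all other pairs of monomials. We have shown that the matrix of $B-B'$ vanishes in every interior row. Its rank is therefore $O(D\rho^{1/2}q)$.

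Extend $B$ and $B'$ to $n$-tuples of polynomials by summing over coordinates. For $v,v'\in(k^n)^D$ and $u,u'\in E_{1/2}$,
$$B'(v\otimes u,v'\otimes u')=\Big(\sum_iv_i\cdot v'_{D-1-i}\Big)B(x^{(D-1)T}u,u').$$
Thus, with $W$ as in Lemma \ref{lemW}, $B'$ vanishes on $(W\otimes E_{1/2})\times(W^\perp\otimes E_{1/2})$, and $B$ has rank $O(nD\rho^{1/2}q)$ there.

Now $B$ is induced by a nondegenerate form on $(k^S)^n$, a space of dimension $nsq$. The restriction of such a form to a pair of subspaces has rank at least the sum of their dimensions minus $nsq$. Hence
$$\varphi_W(1/2)+\varphi_{W^\perp}(1/2)\leq s+O(D\rho^{1/2}).$$
By Lemma \ref{lemhalf}, $s(1/4-s)\leq\epsilon/2+O(D\rho^{1/2})$. This is at most $\epsilon$ when $\rho$ is small in terms of $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
It remains to rule out very small supports. We may assume that $\epsilon\leq1/10$. Take $\rho\leq1/100$ as in Proposition \ref{propgap}, with $\epsilon/22$ in place of $\epsilon$. Let $\theta(f)$ be the proportion of $x\in\F_q$ with $\Tr f(x)=1$.

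Suppose that some $f$ of degree at most $\rho q^{2/3}$ has $0<\theta(f)<1/4-\epsilon/2$. Then $q\geq\rho^{-3/2}\geq1000$. Choose such an $f$ with $\theta=\theta(f)$ largest. For $y\in\F_q$, the polynomial $f_y(x)=f(x)+f(x+y)$ satisfies the same degree bound, and $\theta(f_y)\leq2\theta$. The mean of $\theta(f_y)$ over $y$ is $2\theta(1-\theta)>\theta$. By maximality, some $\theta(f_y)$ is at least $1/4-\epsilon/2$, and so $\theta\geq1/10$.

The set $S$ of Proposition \ref{propgap} then has $1/11\leq s<1/4-\epsilon/2$. So $s(1/4-s)>\epsilon/22$, a contradiction.

Hence $\theta(f)\geq1/4-\epsilon/2$ whenever $\Tr f$ is not constant. Adding a constant of trace $1$ to $f$ gives $\theta(f)\leq3/4+\epsilon/2$ as well. Since $\Sigma_q(f)=(1-2\theta(f))q$, the Theorem follows. \qed

\subsection{Proof of Theorem \ref{thmcode}}
The extremal examples are the familiar words of minimum weight in Reed--Muller codes.

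\begin{lemma}\label{lemexample}
Let $2\leq j<m$ and $\beta_1,\dots,\beta_j\in\F_q$. Then $\prod_i\Tr(\beta_ix)=\Tr f(x)$ on $\F_q$ for some $f$ with $f(0)=0$ and $\deg f<2q^{1-1/j}$. For $j=2$, we may take $\deg f\leq\sqrt q+1$. If the $\beta_i$ are independent over $\F_2$, then the support of $\Tr f$ has size $2^{-j}q$.
\end{lemma}
\begin{proof}
The product is the trace of $\beta_1x\prod_{i\geq2}\Tr(\beta_ix)$. Modulo $x^q-x$, this is a sum of monomials whose exponents have between $1$ and $j$ binary ones. Squaring a monomial preserves its trace and rotates the $m$ bits of its exponent. Some cyclic gap between consecutive ones is at least $m/j$. So we may place the lowest one at position $0$ and the highest at position at most $m-m/j$. This gives the degree bounds, and the last assertion is clear.
\end{proof}

By Theorem \ref{main}, each nonzero codeword has weight at least $(1/4+o(1))q$. Each coordinate in the support of a $j$-dimensional subcode is nonzero in exactly $2^{j-1}$ of its $2^j-1$ nonzero words. The support therefore has size at least $(1/2-2^{-j-1}+o(1))q$.

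Conversely, let $\beta_0,\dots,\beta_j$ be independent over $\F_2$. By Lemma \ref{lemexample}, the words $\Tr(\beta_0x)\Tr(\beta_ix)$ for $1\leq i\leq j$ lie in the code. They span a $j$-dimensional subcode whose support has size $(1/2-2^{-j-1})q$. \qed

\subsection{Proof of Theorem \ref{thmclass}}
Replacing a term $x^{2a}$ of $f$ by $x^a$ does not change the curve. So we may suppose that the set $\mathcal A$ of positive exponents of $f$ consists of odd numbers. Let $L$ be the number of binary digits of $2g+1$. We first limit the exceptional case of Theorem \ref{main}.

\begin{lemma}\label{lemonce}
There is at most one $m>3L/2$ for which the trace of $f$ is constant on $\F_{2^m}$.
\end{lemma}
\begin{proof}
Take such an $m$, and let $a\in\mathcal A$. The term $x^a$ in the trace must cancel, so $a\equiv2^ia'\pmod{2^m-1}$ for some $a'\in\mathcal A$ and $0<i<m$. Thus bit $i$ of $a$ is a one, and the $m-L$ bits below it are zeros. In other words, $a=b+2^ib'$ and $a'=b'+2^{m-i}b$ with $b,b'$ odd. In each of these sums, the two parts are separated by at least $m-L>L/2$ zeros.

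A number below $2^L$ has at most one run of zeros of this length between its ones. So these decompositions are determined by $a$ and $a'$ alone. If the trace were also constant for some $m'>m$, the same argument applied to $a'$ would give $b+2^{i+m'-m}b'\in\mathcal A$. This is impossible when $a$ is the largest element of $\mathcal A$.
\end{proof}

Let $P(u)$ be the numerator of the zeta function of the curve. Then $h=P(1)=2^gP(1/2)$, and so
$$\log\frac h{2^g}=\sum_{m\geq1}\frac{\Sigma_{2^m}(f)}{m2^m}.$$
Fix $\epsilon>0$. For $m\leq3L/2$ we use the trivial bound. By Theorem \ref{main} and Lemma \ref{lemonce}, we have $|\Sigma_{2^m}(f)|\leq(1/2+\epsilon)2^m$ for all but $O_\epsilon(1)$ of the $m$ with $3L/2<m\leq2L$. By (\ref{weil}), the terms with $m>2L$ contribute $O(1/L)$. Altogether,
$$\left|\log\frac h{2^g}\right|\leq\log\frac{3L}2+\gamma+\left(\frac12+\epsilon\right)\log\frac43+O_\epsilon\left(\frac1L\right).$$
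Since $\frac32\sqrt{4/3}=\sqrt3$ and $L\sim\log_2g$, the Theorem follows. \qed

\end{document}
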